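# Hamiltonian Mean Field Systems and the Inhomogeneous Balescu–Lenard Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles with a smooth Hamiltonian pair interaction of strength $1/N$, sampled from a linearly stable, spatially inhomogeneous steady state with an integrable mean field. We prove that for $1\ll t\le N^{1/4-\varepsilon}$ the distribution of actions drifts at the rate given by the inhomogeneous Balescu–Lenard operator of Heyvaerts and Chavanis, collective effects included. The dynamics is deterministic, and the state need not be close to thermal equilibrium. The law holds for single realizations, apart from a contribution of zero frequency resonances, which we compute and which can stay random. An example shows that the exponent $1/4$ cannot be improved in this generality. The kinetic time scale $t\sim N$ is not reached.

## 1. Introduction

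### 1.1 Main objectives

A large system with long range forces follows the Vlasov equation on times of order one. Near a stable steady state, its further evolution is a finite $N$ effect. For homogeneous states this effect is described by the equation of Lenard [19] and Balescu [1]. Stellar systems are not homogeneous. For them, Heyvaerts [16] and Chavanis [7] formally derived the following equation for the distribution $F$ of the actions $J\in\mathbb R^d$:

$$
\partial_tF=\frac{\pi(2\pi)^d}{N}\sum_{k,k'\in\mathbb Z^d}k\cdot\nabla\!\int|\psi_{kk'}(J,J',k\cdot\Omega)|^2\,\delta(k\cdot\Omega-k'\cdot\Omega')\,(k\cdot\nabla-k'\cdot\nabla')F(J)F(J')\,dJ'. \tag{1.1}
$$

Here $\Omega$ and $\Omega'$ are the orbital frequencies at $J$ and $J'$, and $\psi_{kk'}$ are the Fourier coefficients of the interaction dressed by the linear response of the system.

Equation (1.1) is the basic kinetic equation of stellar dynamics. To our knowledge, its collision term has not been derived rigorously from particle dynamics on any time scale. The known derivations concern homogeneous states [8, 11] or a tagged particle near thermal equilibrium [9].

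Our aim is to prove that the right side of (1.1) is the leading correction to the mean field limit, and to determine how long the resulting linear drift lasts. The main result is Theorem 5.1, which covers all times $1\ll t\le N^{1/4-\varepsilon}$. Theorem 6.1 shows that the exponent is optimal under our assumptions. On these times $F$ changes very little. We do not prove that solutions of (1.1) describe the system at $t\sim N$.

### 1.2 The basic setting and the strategy of the proof

Let $\mathcal M$ be a symplectic manifold of dimension $2d$, with Liouville measure $dz$ and Poisson bracket $\{\cdot,\cdot\}$. Let $H_0(z)$ and $\Psi(z,z')=\Psi(z',z)$ be smooth real functions. The particles move under the Hamiltonian

$$
H_N=\sum_iH_0(z_i)+\frac1{2N}\sum_{i,j}\Psi(z_i,z_j).
$$

We assume that its flow is complete, and that $\nabla_z\Psi$ is bounded for $z$ in compact sets, uniformly in $z'$. Write $\Psi\mu=\int\Psi(\cdot,z')\mu(dz')$. The empirical measure $\mu_t=N^{-1}\sum_i\delta_{z_i(t)}$ satisfies

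$$
\frac d{dt}\langle a,\mu_t\rangle=\langle\{a,H_0+\Psi\mu_t\},\mu_t\rangle. \tag{1.2}
$$

The initial points are independent, with a smooth compactly supported probability density $f$. Put $h=H_0+\Psi f$.

**(A1) Integrability.** On a neighbourhood $\mathcal O$ of $\operatorname{supp}f$, smooth functions $J=(J_1,\dots,J_n)$ in involution generate an action of the torus $(\mathbb R/2\pi\mathbb Z)^n$, written $z\mapsto z+\vartheta$. On $\mathcal O$ we have $h=h_0(J)$ and $f=F(J)$, with $h_0$ and $F$ smooth.

Thus the flow of $h$ is $\Phi_tz=z+t\Omega(z)$, where $\Omega=\nabla h_0(J)$. We allow $n<d$. With $d\vartheta$ the normalized Haar measure, the Fourier components of a function $a$ are

$$a_k(z)=\int e^{-ik\cdot\vartheta}a(z+\vartheta)\,d\vartheta .$$

**(A2) Twist.** One of the following holds.

- (a) The map $z\mapsto\Omega(z)\in\mathbb R^n$ is a submersion on $\operatorname{supp}f$.
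- (b) We have $d=n=1$, the set $\mathcal O$ is a disc centred at the origin in canonical coordinates $(x,y)$, $J=(x^2+y^2)/2$, and $h_0''$ does not vanish.

The linear response of $f$ to a potential $v$ is given by

$$
M(t)v=\{v,f\}\circ\Phi_{-t},\qquad M^\omega=\int_0^\infty e^{i\omega t}M(t)\,dt,\qquad \operatorname{Im}\omega\ge0 .
$$

**(A3) Stability.** For $\operatorname{Im}\omega\ge0$, the equation $v=\Psi M^\omega v$ has no nonzero smooth solution.

The dressed interaction is $\Psi^\omega=(1-\Psi M^\omega)^{-1}\Psi$. We denote its kernel by the same symbol and set

$$
\psi_{kk'}(z,z',\omega)=\iint e^{-ik\cdot\vartheta+ik'\cdot\vartheta'}\Psi^\omega(z+\vartheta,z'+\vartheta')\,d\vartheta\,d\vartheta' .
$$

Fix a real test function $\phi\in C_c^\infty(\mathcal M)$ that is a function of $J$ near $\operatorname{supp}f$. Gradients of $\phi$ and $F$ are taken in $J$, and primes denote values at $z'$. The weak form of the collision term in (1.1), without the factor $1/N$, is

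$$
Q(\phi)=-\pi\sum_{k,k'}\iint (k\cdot\nabla\phi)\,|\psi_{kk'}|^2\,\delta(k\cdot\Omega-k'\cdot\Omega')\,\big(f'\,k\cdot\nabla F-f\,k'\cdot\nabla F'\big)\,dz\,dz'. \tag{1.3}
$$

In the term containing $\nabla F$ we integrate first in $z$, with $\psi_{kk'}$ taken at $\omega=k'\cdot\Omega'$. In the other term we integrate first in $z'$, at $\omega=k\cdot\Omega$. Section 2 shows that all these objects are well defined.

Let $Q_*(\phi)$ be the part of (1.3) with $k'\ne0$. The remaining part is expressed through the quadratic form

$$
S(v)=-\pi\sum_k\int\delta(k\cdot\Omega)\,(k\cdot\nabla\phi)(k\cdot\nabla F)\,|v_k|^2\,dz. \tag{1.4}
$$

Finally, put $\nu_t=\sqrt N(\mu_t-f)$. Let $\bar\nu_0$ be the average of $\nu_0$ over the torus action, and call $w_N=\Psi^0\bar\nu_0$ the *frozen field*. We shall prove that

$$
\langle\phi,\mu_t-\mu_0\rangle=\frac tN\big(Q_*(\phi)+S(w_N)+o(1)\big),\qquad 1\ll t\le N^{1/4-\varepsilon},
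$$

by carrying out four tasks.

T1) Solving the linearized Vlasov equation with bounds that are uniform in time.

T2) Showing that its solution started from one particle becomes a dressed particle, whose mean flux gives (1.3).

T3) Comparing $\nu_t$ with the solution of the linearized equation up to time $N^{1/4-\varepsilon}$.

T4) Proving a law of large numbers for the resulting quadratic functional of the initial points.

### 1.3 Basic examples

In the following examples $h=|p|^2/2+V(q)$ and $\Psi=gW(|q-q'|)$, where the pair potential is smooth with bounded derivatives. Softened gravity is allowed. Given $V$ and $F$, the external potential is $V-\Psi f$. By estimate (2.2) below, (A3) holds at least when $|g|$ is small. The theorems themselves require no smallness.

**Example 1.1 (one-dimensional wells).** For $V=q^2/2+q^4$, condition (A2)(b) holds, and $F$ may be positive at the centre. Since $\Omega>0$, we have $S=0$.

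**Example 1.2 (discs).** In the plane, take the isochrone potential $V=-(1+\sqrt{1+|q|^2})^{-1}$. In terms of the radial action $J_r$ and the angular momentum $L>0$,

$$
h_0=\zeta(J_r+\ell(L)),\qquad \zeta(s)=-\frac1{2s^2},\qquad \ell(L)=\tfrac12\big(L+\sqrt{L^2+4}\big).
$$

The Hessian determinant of $h_0$ is $\zeta'\zeta''\ell''\neq0$. Hence (A2)(a) holds for $F$ compactly supported in $\{J_r>0,\ L>0\}$.

A torus invariant measure $\nu$ is rotation invariant, and then so is $\Psi^0\nu$. Its only Fourier components have $k=(k_1,0)$, and the radial frequency does not vanish. Thus $S(\Psi^0\nu)=0$.

**Example 1.3 (spherical clusters).** The same potential in $\mathbb R^3$ gives an example with $d=3$, $n=2$ and $L=|q\times p|$. Rotation invariance again gives $S(\Psi^0f)=0$. However, $w_N$ is not rotation invariant, so this argument does not apply to $S(w_N)$.

### 1.4 Plan of the paper

Section 2 deals with phase mixing and the dressed interaction, which is task T1). Section 3 identifies the collision term and completes T2). Section 4 contains the nonlinear estimate T3). The main theorem is proved in Section 5, and the optimality of its time range in Section 6. Section 7 discusses related work and the origin of the methods.

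### 1.5 Main notations

$K\subset\mathcal O$ is a compact torus invariant domain with smooth boundary that contains $\operatorname{supp}f$ in its interior. We take it so small that $\phi$ is a function of $J$ on $K$. A regular superlevel set of an invariant cutoff function will do.

$H^m$ is the complex Sobolev space on $K$ and $H^{-m}$ is its dual. The norms are $\|\cdot\|_{\pm m}$, and the pairing $\langle\cdot,\cdot\rangle$ is bilinear. The operator $\Psi$ is bounded from $H^{-m}$ to $H^{m'}$ for all $m,m'$.

$m_0=d+6$ and $m_1=m_0+n+1$. The space $H^{m_0}$ is an algebra and embeds in $C^5(K)$.

$e_\xi=e^{i\xi\cdot\Omega}$ for $\xi\in\mathbb R^n$. Directly from the definitions,

$$
(ae_\xi)\circ\Phi_t=\sum_ka_ke_{\xi+tk},\qquad \{v,f\}_k=i(k\cdot\nabla F)v_k,\qquad \{\phi,v\}_k=-i(k\cdot\nabla\phi)v_k. \tag{1.5}
$$

Integration by parts in $\vartheta$ gives $\|a_k\|_m\le C(1+|k|)^{-p}\|a\|_{m+p}$. Therefore

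$$
\sum_k(1+|k|)^p\|a_k\|_m\le C\|a\|_{m+p+n+1}. \tag{1.6}
$$

$\delta^k_z$ is the measure defined by $\langle a,\delta_z^k\rangle=a_{-k}(z)$. It satisfies

$$
\delta_z=\sum_k\delta_z^k,\qquad \delta^k_{z+\vartheta}=e^{-ik\cdot\vartheta}\delta^k_z,\qquad \overline{\delta_z^k}=\delta_z^{-k},\qquad \|\delta_z^k\|_{-m_1}\le C(1+|k|)^{-n-1}.
$$

In this notation, $\psi_{kk'}(z,z',\omega)=\langle\overline{\delta_z^k},\Psi^\omega\delta_{z'}^{k'}\rangle$.

Constants $C$ never depend on $N$ or $t$. Assumptions (A1)–(A3) are in force throughout.

## 2. Phase mixing and the dressed interaction

**Proposition 2.1.** *For $k\ne0$ and $\xi\in\mathbb R^n$,*

$$
\Big|\int a_ke_\xi\{v,f\}\,dz\Big|\le C(1+|\xi|)^{-2}\|a_k\|_{m_0}\|v\|_{m_0}. \tag{2.1}
$$

*For $k=0$ the integral vanishes. Moreover, for $k\neq0$ the law of $k\cdot\Omega$ under $f$ has no atoms.*

*Proof.* The case $k=0$ follows from $\{v,f\}_0=0$. The absence of atoms is immediate from (A2).

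In case (a), there are smooth vector fields $Y_j$ near $\operatorname{supp}f$ with $Y_j\Omega_l=\delta_{jl}$. Then $Y_je_\xi=i\xi_je_\xi$, and two integrations by parts give (2.1).

In case (b), we may replace $a_k\{v,f\}$ by its angular average. This is a compactly supported radial $C^4$ function. It vanishes at the origin, because $a_k$ does. By Whitney's theorem on even functions [25], it equals $G(J)$, where $G(0)=0$ and $\|G\|_{C^2}\le C\|a_k\|_{m_0}\|v\|_{m_0}$. The integral is

$$2\pi\int_0^\infty G(J)e^{i\xi h_0'(J)}\,dJ .$$

Integrate by parts twice. The first boundary term vanishes, and (2.1) follows. $\square$

Since $\langle a,M(t)v\rangle=\sum_k\int a_ke_{tk}\{v,f\}\,dz$, we obtain

$$
\|M(t)v\|_{-m_1}\le C(1+t)^{-2}\|v\|_{m_0}. \tag{2.2}
$$

Hence $M^\omega:H^{m_0}\to H^{-m_1}$ is well defined and norm continuous in $\omega$, and it tends to zero as $\omega\to\pm\infty$.

Let $G=c\,(k\cdot\nabla F)|v_k|^2$, where $c$ is a smooth real function of $J$ and $k\ne0$. By (2.1), the image of $G\,dz$ under $k\cdot\Omega$ has an integrable Fourier transform. So it has a continuous density, and this density is the meaning of our delta integrals:

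$$
\int\delta(k\cdot\Omega-\omega)\,G\,dz=\frac1\pi\operatorname{Re}\int_0^\infty\!\!\int e^{it(\omega-k\cdot\Omega)}G\,dz\,dt .
$$

Combining this with (1.5), we get for real $\omega$ and smooth $v$

$$
\operatorname{Im}\langle\bar v,M^\omega v\rangle=\pi\sum_k\int\delta(k\cdot\Omega-\omega)(k\cdot\nabla F)|v_k|^2\,dz, \tag{2.3}
$$

$$
\operatorname{Re}\langle\overline{\{\phi,v\}},M^\omega v\rangle=-\pi\sum_k\int\delta(k\cdot\Omega-\omega)(k\cdot\nabla\phi)(k\cdot\nabla F)|v_k|^2\,dz. \tag{2.4}
$$

Both series converge absolutely, uniformly in $\omega$.

We need the Paley–Wiener theorem for operator kernels ([13]; see also [22, Chapter 0]). Let $X$ be a Banach space, and let $\mathcal A\in L^1(\mathbb R_+;\mathcal L(X))$. Suppose that $1-\int_0^\infty e^{i\omega t}\mathcal A(t)\,dt$ is invertible whenever $\operatorname{Im}\omega\ge0$. Then there is $R\in L^1(\mathbb R_+;\mathcal L(X))$ with

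$$R=\mathcal A+\mathcal A*R=\mathcal A+R*\mathcal A .$$

**Proposition 2.2.** *Let $m\ge m_1$.*

*(i) There is a real kernel $R\in L^1(\mathbb R_+;\mathcal L(H^{-m}))$ with the following property. For continuous $g$ on any interval $[0,T]$, the equation*

$$
\nu_t=g_t+\int_0^tM(t-s)\Psi\nu_s\,ds \tag{2.5}
$$

*has the unique continuous solution $\nu=g+R*g$.*

*(ii) The kernel of $\Psi^\omega$ is smooth, with all derivatives bounded uniformly in real $\omega$. Moreover,*

$$
\Psi^\omega=\Psi+\Psi^\omega M^\omega\Psi=\Psi(1-M^\omega\Psi)^{-1},\qquad 1+\int_0^\infty e^{i\omega t}R(t)\,dt=(1-M^\omega\Psi)^{-1}=1+M^\omega\Psi^\omega. \tag{2.6}
$$

*Proof.* The kernel $M(t)\Psi$ is norm continuous on $H^{-m}$, and it is integrable by (2.2). The operator $M^\omega\Psi$ is compact. If $\nu=M^\omega\Psi\nu$, then $\Psi\nu=0$ by (A3), and hence $\nu=0$. By the Fredholm alternative, $1-M^\omega\Psi$ is invertible. The Paley–Wiener theorem now gives (i).

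The formulas (2.6) are resolvent identities. They give

$$\Psi^\omega=\Psi+\Psi(1-M^\omega\Psi)^{-1}M^\omega\Psi .$$

The operator between the two factors $\Psi$ is continuous in $\omega\in\mathbb R$ and tends to zero at infinity. It is therefore uniformly bounded, and the bounds on the kernel follow. $\square$

In particular, $\psi_{kk'}$ and its derivatives in $z,z'$ decay faster than any power of $|k|+|k'|$. So (1.3) is well defined.

The next identity is an optical theorem. It will produce the friction term.

**Proposition 2.3.** *For real $\omega$,*

$$
\operatorname{Im}\psi_{kk}(z,z,\omega)=\pi\sum_{k'}\int\delta(k'\cdot\Omega'-\omega)\,(k'\cdot\nabla F')\,|\psi_{kk'}(z,z',\omega)|^2\,dz'. \tag{2.7}
$$

*Proof.* Write $D=\Psi^\omega$ and $M=M^\omega$, and take adjoints with respect to the form $\langle\bar a,b\rangle$. We have $\Psi^*=\Psi$ and $DM\Psi=D-\Psi$. Hence $D^*=\Psi(1+M^*D^*)$, and

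$$
DMD^*=(D-\Psi)(1+M^*D^*)=D+DM^*D^*-D^* .
$$

Thus $D-D^*=D(M-M^*)D^*$. Evaluating both quadratic forms at $\delta_z^k$ gives

$$\operatorname{Im}\psi_{kk}(z,z,\omega)=\operatorname{Im}\langle\bar y,My\rangle,\qquad y=D^*\delta_z^k .$$

Since $y_{k'}(z')=\overline{\psi_{kk'}(z,z',\omega)}$, the claim follows from (2.3). $\square$

## 3. Dressed particles and the collision term

Fix $m\ge m_1$, and put $r(t)=\int_t^\infty\|R(s)\|\,ds$. Let $\lambda_t^z$ be the solution of (2.5) with $g_t=\delta_{\Phi_tz}$. This is the linearized Vlasov evolution of a unit mass placed at $z$. With $\omega=k\cdot\Omega(z)$, define

$$
\Lambda_k^z=(1-M^\omega\Psi)^{-1}\delta_z^k=\delta_z^k+M^\omega\Psi^\omega\delta_z^k .
$$

Then

$$
\Psi\Lambda_k^z=\Psi^\omega\delta_z^k,\qquad \overline{\Lambda_k^z}=\Lambda_{-k}^z,\qquad \Lambda_k^{z+\vartheta}=e^{-ik\cdot\vartheta}\Lambda_k^z,\qquad \sum_k\sup_z\|\Lambda_k^z\|_{-m}<\infty. \tag{3.1}
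$$

**Proposition 3.1.** *Uniformly in $z\in K$ and $t\ge0$,*

$$
\|\lambda_t^z\|_{-m}\le C,\qquad \Big\|\lambda_t^z-\sum_ke^{-itk\cdot\Omega(z)}\Lambda_k^z\Big\|_{-m}\le Cr(t).
$$

*Proof.* By Proposition 2.2,

$$\lambda_t^z=\delta_{\Phi_tz}+\int_0^tR(s)\delta_{\Phi_{t-s}z}\,ds ,$$

which gives the first bound. Extending the integral to $(0,\infty)$ costs at most $Cr(t)$. Now insert $\delta_{\Phi_{t-s}z}=\sum_ke^{-i(t-s)k\cdot\Omega}\delta_z^k$ and use (2.6). $\square$

The flux of $\phi$ is measured by the bilinear form

$$
B(\nu,\nu')=\langle\{\phi,\Psi\nu\},\nu'\rangle,
$$

which is bounded on $H^{-m}$.

**Proposition 3.2.** *(i) We have*

$$
\int\sum_{k\ne0}B(\Lambda_{-k}^z,\Lambda_k^z)\,f(z)\,dz=Q_*(\phi).
$$

*(ii) Let $\nu$ be a real torus invariant measure on $K$, and put $\Lambda=\nu+M^0\Psi^0\nu$. Then $B(\Lambda,\Lambda)=S(\Psi^0\nu)$.*

*(iii) We have $Q(\phi)-Q_*(\phi)=\int S(\Psi^0\delta_z^0)f(z)\,dz$.*

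*Proof.* (i) The terms with indices $k$ and $-k$ are conjugate, so we may take real parts. Put $\omega=k\cdot\Omega(z)$ and $v=\Psi^\omega\delta_z^k$. Then

$$
B(\Lambda_{-k}^z,\Lambda_k^z)=\langle\overline{\{\phi,v\}},\delta_z^k\rangle+\langle\overline{\{\phi,v\}},M^\omega v\rangle. \tag{3.2}
$$

By (1.5), the first term equals $i(k\cdot\nabla\phi)\overline{\psi_{kk}(z,z,\omega)}$. Its real part is $(k\cdot\nabla\phi)\operatorname{Im}\psi_{kk}(z,z,\omega)$. Insert (2.7), sum over $k$ and integrate against $f$. The result is the part of (1.3) that contains $\nabla F'$. This part has no terms with $k'=0$.

For the second term of (3.2), rename $(z,k)$ as $(z',k')$, so that $v_k(z)=\psi_{kk'}(z,z',\omega)$. Apply (2.4), sum over $k'\ne0$ and integrate against $f(z')$. The result is the part of $Q_*$ that contains $\nabla F$.

(ii) The function $v=\Psi\Lambda=\Psi^0\nu$ is real. Since $\{\phi,v\}_0=0$ and $\nu$ is invariant, $\langle\{\phi,v\},\nu\rangle=0$. The remaining term is $S(v)$, by (2.4) with $\omega=0$.

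(iii) Compare the terms $k'=0$ of (1.3) with (1.4). $\square$

## 4. Fluctuations of the particle system on long time intervals

Fix $\varepsilon\in(0,1/4)$, and put

$$
T=N^{1/4-\varepsilon},\qquad \varpi(\xi)=1+|\xi|/T,\qquad Z=\sup_{\xi\in\mathbb R^n}\varpi(\xi)^{-1}\|e_\xi\nu_0\|_{-m_0}.
$$

A transported test function oscillates at frequencies of order $T$, so its Sobolev norms are large. The variable $Z$ records the fact that these oscillations hardly increase the sampling error.

**Proposition 4.1.** *For every $q$, we have $\mathbb P(Z>N^{\varepsilon/4})\le C_qN^{-q}$.*

*Proof.* Both $e_\xi\nu_0$ and its gradient in $\xi$ are sums of $N$ independent centred random vectors in the Hilbert space $H^{-m_0}$, divided by $\sqrt N$. The summands are bounded uniformly in $\xi$. By the Marcinkiewicz–Zygmund inequality, the $p$th moments of both sums are bounded by constants $C_p$.

For $p>n$, Morrey's inequality gives the same bound for the supremum of $\|e_\xi\nu_0\|_{-m_0}$ over any unit cube. Therefore

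$$
\mathbb EZ^p\le C_p\sum_{j\in\mathbb Z^n}\varpi(j)^{-p}\le C_pT^n .
$$

Take $p$ large and apply Markov's inequality. $\square$

Let $\nu_t^{\rm lin}=\int\lambda_t^z\,\nu_0(dz)$ be the solution of the linearized equation with initial value $\nu_0$.

**Theorem 4.1.** *Let $m$ be large enough, depending on $\varepsilon$. For all large $N$, the following holds on the event $\{Z\le N^{\varepsilon/4}\}$. All particles stay in $K$ up to time $T$, and for $t\le T$*

$$
\|\nu_t^{\rm lin}\|_{-m}\le CN^{\varepsilon/4},\qquad \|\nu_t-\nu_t^{\rm lin}\|_{-m}\le CN^{-\varepsilon}. \tag{4.1}
$$

*Proof.* Put

$$A=N^{\varepsilon/2},\qquad \gamma=T^2AN^{-1/2}=N^{-3\varepsilon/2},\qquad l=\lceil1/\varepsilon\rceil .$$

Then $\sqrt N\gamma^l\le1$. Define $m(0)=m_0$ and $m(j+1)=m(j)+j+n+4$, and take any $m\ge m(l+1)$.

Choose a smooth torus invariant function $\chi$ that equals $1$ on $\operatorname{supp}f$ and is supported in the interior of $K$. Let $t^*\le T$ be the largest time such that, on $[0,t^*]$,

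$$
\min_i\chi(z_i(t))\ge\tfrac12,\qquad \|\nu_t\|_{-m}\le A. \tag{4.2}
$$

On this interval the potential $u_t=\Psi\nu_t$ satisfies $\|u_t\|_{m'}\le C_{m'}A$ for every $m'$. We estimate $\nu_t$ on $[0,t^*]$ and then show that $t^*=T$.

*Step 1: Duhamel's formula.* We have $H_0+\Psi\mu_t=h+N^{-1/2}u_t$. Also $\{f,h\}=0$, and $\int\{b,u\}f\,dz=\int b\{u,f\}\,dz$. Applying (1.2) to the test function $b\circ\Phi_{t-s}$ gives

$$
\langle b,\nu_t\rangle=\langle b\circ\Phi_t,\nu_0\rangle+\int_0^t\langle b,M(t-s)u_s\rangle\,ds+\langle b,\rho_t\rangle, \tag{4.3}
$$

where

$$
\langle b,\rho_t\rangle=N^{-1/2}\int_0^t\langle\{b\circ\Phi_{t-s},u_s\},\nu_s\rangle\,ds .
$$

Take $b=ae_\xi$ and use (1.5). For $0\le s\le T$ we have

$$
\varpi(\xi+sk)\le(1+|k|)\varpi(\xi). \tag{4.4}
$$

By (1.6), the first term on the right of (4.3) therefore satisfies

$$
|\langle(ae_\xi)\circ\Phi_t,\nu_0\rangle|\le CZ\,\varpi(\xi)\|a\|_{m(1)}. \tag{4.5}
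$$

By Proposition 2.1, the second term is at most

$$
CA\sum_{k\ne0}\|a_k\|_{m_0}\int_0^t(1+|\xi+sk|)^{-2}\,ds\le CA\|a\|_{m(1)}. \tag{4.6}
$$

The last bound is uniform in both $t$ and $\xi$.

*Step 2: iteration.* We claim that for $0\le j\le l$, $t\le t^*$, all $\xi$ and all smooth $a$,

$$
|\langle ae_\xi,\nu_t\rangle|\le C_j\|a\|_{m(j)}\,\varpi(\xi)^{j+1}\big(A+\sqrt N\gamma^j\big). \tag{4.7}
$$

For $j=0$ this holds because $\nu_t$ has total variation at most $2\sqrt N$.

Assume (4.7) for some $j$. With $\eta=\xi+(t-s)k$, we have

$$
\{a_ke_\eta,u_s\}=e_\eta\big(\{a_k,u_s\}+ia_k\,\eta\cdot\{\Omega,u_s\}\big).
$$

Since $1+|\eta|\le T\varpi(\eta)$, the function in parentheses has $H^{m(j)}$ norm at most $CAT\varpi(\eta)\|a_k\|_{m(j)+1}$. Apply (4.7) to it, integrate over $s\le t\le T$, and sum over $k$ using (4.4) and (1.6). This gives

$$
|\langle ae_\xi,\rho_t\rangle|\le C\gamma\,\|a\|_{m(j+1)}\,\varpi(\xi)^{j+2}\big(A+\sqrt N\gamma^j\big). \tag{4.8}
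$$

Since $\gamma\le1$ and $Z\le A$, estimates (4.5), (4.6) and (4.8) give (4.7) with $j+1$ in place of $j$. The claim is proved.

Now take $j=l$ and $\xi=0$ in (4.8). We obtain

$$
\|\rho_t\|_{-m}\le C\gamma A=CN^{-\varepsilon}. \tag{4.9}
$$

*Step 3: conclusion.* Formula (4.3) is equation (2.5) with source $(\Phi_t)_*\nu_0+\rho_t$. Hence

$$\nu=\nu^{\rm lin}+\rho+R*\rho .$$

Since $R$ is integrable, (4.5) with $\xi=0$ and (4.9) give (4.1) on $[0,t^*]$. In particular, $\|\nu_t\|_{-m}\le A/2$ there for large $N$.

Moreover, $\{\chi,h\}=0$, so

$$|\chi(z_i(t))-1|\le CTAN^{-1/2}\to0 .$$

Both inequalities in (4.2) are thus strict at $t^*$. By continuity, $t^*=T$. $\square$

## 5. The Balescu–Lenard term as the leading correction to the mean field limit

We need one elementary fact about quadratic statistics. For a bounded measurable function $G$ on $K\times K$, put $V_N(G)=\iint G\,d\nu_0\,d\nu_0$.

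**Proposition 5.1.** *We have*

$$
\mathbb EV_N(G)=\int G(z,z)f\,dz-\iint Gff'\,dz\,dz',\qquad \operatorname{Var}V_N(G)\le C\|G\|^2_{L^2(f\otimes f)}+\frac CN\sup|G|^2 .
$$

*Proof.* Let $\tilde G$ be $G$ centred in each variable with respect to $f$. Then $V_N(G)=N^{-1}\sum_{i,j}\tilde G(z_i(0),z_j(0))$. The diagonal terms are independent. They give the mean and the second part of the variance bound. The off-diagonal terms are centred, and those belonging to different pairs $\{i,j\}$ are orthogonal. They give the first part. $\square$

We can now state the main result.

**Theorem 5.1.** *Assume (A1)–(A3). Let $\varepsilon\in(0,1/4)$, and let $\phi$ be a test function as in Section 1.2. There are a constant $C$ and a function $\varrho$ with $\varrho(t)\to0$ as $t\to\infty$, both independent of $N$, such that the following estimates hold for $0<t\le N^{1/4-\varepsilon}$.*

*(i) The mean distribution of actions satisfies*

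$$
\Big|N\frac d{dt}\mathbb E\langle\phi,\mu_t\rangle-Q(\phi)+S(\Psi^0f)\Big|\le\varrho(t)+CN^{-3\varepsilon/4}.
$$

*(ii) A single realization satisfies*

$$
\Big\|\frac Nt\langle\phi,\mu_t-\mu_0\rangle-Q_*(\phi)-S(w_N)\Big\|_{L^2(\mathbb P)}\le\varrho(t)+CN^{-3\varepsilon/4}.
$$

*Proof.* It suffices to consider large $N$. Take $m$ as in Theorem 4.1.

*Step 1: reduction to the linearized flow.* On $K$ we have $\{\phi,h\}=\{\phi,f\}=0$. As long as all particles are in $K$, equation (1.2) therefore gives the exact identity

$$
N\frac d{dt}\langle\phi,\mu_t\rangle=B(\nu_t,\nu_t).
$$

Put $B_t(z,z')=B(\lambda_t^z,\lambda_t^{z'})$, so that $B(\nu_t^{\rm lin},\nu_t^{\rm lin})=V_N(B_t)$. On the event of Theorem 4.1,

$$
\Big|N\frac d{dt}\langle\phi,\mu_t\rangle-V_N(B_t)\Big|\le CN^{-3\varepsilon/4}.
$$

Off this event both terms are $O(N)$, by (1.2) and Proposition 3.1. Proposition 4.1 then gives

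$$
\sup_{t\le T}\Big\|N\frac d{dt}\langle\phi,\mu_t\rangle-V_N(B_t)\Big\|_{L^2(\mathbb P)}\le CN^{-3\varepsilon/4}. \tag{5.1}
$$

*Step 2: the frozen part.* Put $B^0(z,z')=B(\Lambda_0^z,\Lambda_0^{z'})$. We have

$$\int\Lambda_0^z\,\nu_0(dz)=\bar\nu_0+M^0w_N .$$

So Propositions 3.2 and 5.1 give

$$
V_N(B^0)=S(w_N),\qquad \mathbb ES(w_N)=Q(\phi)-Q_*(\phi)-S(\Psi^0f). \tag{5.2}
$$

*Step 3: the oscillating part.* The kernels $G_t=B_t-B^0$ are uniformly bounded. By Proposition 3.1,

$$
G_t(z,z')=\sum_{(k,k')\ne(0,0)}e^{-it(k\cdot\Omega+k'\cdot\Omega')}B(\Lambda_k^z,\Lambda_{k'}^{z'})+O(r(t)). \tag{5.3}
$$

The series converges absolutely and uniformly.

Use the torus invariance of $f$ together with (3.1). Every term of the series has integral zero against $f\otimes f$. On the diagonal $z=z'$, only the terms with $k+k'=0$ survive integration against $f$. By Propositions 5.1 and 3.2(i),

$$
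\mathbb EV_N(G_t)=Q_*(\phi)+O(r(t)). \tag{5.4}
$$

Statement (i) follows from (5.1), (5.2) and (5.4).

For (ii), put $\bar G_t=t^{-1}\int_0^tG_s\,ds$. Let $(k,k')\ne(0,0)$. By Proposition 2.1, $k\cdot\Omega+k'\cdot\Omega'\ne0$ almost everywhere with respect to $f\otimes f$. Hence (5.3) and dominated convergence give

$$\|\bar G_t\|_{L^2(f\otimes f)}\to0\qquad\text{as }t\to\infty .$$

This norm does not depend on $N$. By (5.4) and Proposition 5.1,

$$
\|V_N(\bar G_t)-Q_*(\phi)\|_{L^2(\mathbb P)}\le C\Big(\frac1t\int_0^tr(s)\,ds+\|\bar G_t\|_{L^2(f\otimes f)}+N^{-1/2}\Big).
$$

Average (5.1) over $[0,t]$ and use (5.2). This proves (ii). $\square$

**Corollary 5.1.** *Let $t_N\to\infty$, with $t_N\le N^{1/4-\varepsilon}$.*

*(i) Suppose that $S(\Psi^0\nu)=0$ for every real torus invariant measure $\nu$, as in Examples 1.1 and 1.2. Then*

$$
\frac N{t_N}\langle\phi,\mu_{t_N}-\mu_0\rangle\to Q(\phi)\qquad\text{in }L^2(\mathbb P).
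$$

*(ii) In general, this quantity converges in law to $Q_*(\phi)+S(w)$. Here $w$ is the centred Gaussian field with the covariance of $\Psi^0\delta_z^0$, where $z$ has density $f$.*

*Proof.* In case (i), $S(w_N)=0$, and $Q=Q_*$ by Proposition 3.2(iii). For (ii), apply the central limit theorem to $w_N$ in the Hilbert space $H^{m_1+1}$. The form $S$ is continuous on this space by (2.2) and (2.4). $\square$

**Remark 5.1.** The term $S(\Psi^0f)$ comes from the centring in Proposition 5.1, that is, from fixing the number of particles. It vanishes in all three examples of Section 1.3. In those examples, the mean drift is exactly the one given by (1.1).

**Remark 5.2.** Under (A2)(a), one can take $\varrho(t)=O(t^{-p})$ in Theorem 5.1(i), for any $p$. Indeed, further integrations by parts show that $\mathcal A(t)=M(t)\Psi$ is $O(t^{-p-2})$ on $H^{-m}$ for large $m$. Multiply the equation $R=\mathcal A+\mathcal A*R$ by $t^j$ and expand $t^j=((t-s)+s)^j$. Induction on $j$ then shows that $t^jR\in L^1$ for $j\le p$.

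## 6. Optimality of the time scale

The frozen field has size $N^{-1/2}$ in the Hamiltonian. It can trap resonant particles, and the libration period is of order $N^{1/4}$. The following example makes this precise.

Let $\mathcal M=(\mathbb R/2\pi\mathbb Z)^2\times\mathbb R^2$, and take

$$
H_0=\frac{|p|^2}2,\qquad \Psi=\sin p_2\cos q_1'+\sin p_2'\cos q_1,\qquad f=\frac{F_1(p_1)F_2(p_2)}{(2\pi)^2}.
$$

Here $F_1$ and $F_2$ are smooth compactly supported probability densities, and $F_2$ is even. Let $\phi=\phi_1(p_1)\phi_2(p_2)$, with $\phi_2=1$ near $\operatorname{supp}F_2$. Assume that $\dot\phi_1(0)\dot F_1(0)\ne0$, where dots on $\phi_1$ and $F_1$ denote derivatives.

**Theorem 6.1.** *This system satisfies (A1)–(A3), with $S(\Psi^0f)=0$ and $Q(\phi)\neq0$. Nevertheless,*

$$
\sup_{t\ge0}|\mathbb E\langle\phi,\mu_t-\mu_0\rangle|\le CN^{-3/4}. \tag{6.1}
$$

*Consequently, both conclusions of Theorem 5.1 fail on $(0,t_N]$ whenever $t_N/N^{1/4}\to\infty$.*

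*Proof.* Since $\Psi f=0$, we have $h=H_0$ and $J=\Omega=p$. This gives (A1) and (A2).

The function $\sin p_2$ is torus invariant. So $M^\omega\sin p_2=0$, and $\Psi M^\omega\cos q_1=c(\omega)\sin p_2$ for some scalar $c(\omega)$. Hence $\Psi M^\omega$ is nilpotent, (A3) holds, and

$$
\Psi^\omega=\Psi+c(\omega)\sin p_2\sin p_2' .
$$

It follows that $\Psi^0f=0$. Also $\psi_{kk'}=0$ when $k$ and $k'$ are both nonzero, so $Q_*=0$.

Put $\alpha=N^{-1}\sum_i\sin p_{i,2}(0)$. Then $w_N=\sqrt N\alpha\,(\cos q_1+c(0)\sin p_2)$, and

$$
S(w_N)=-\frac\pi2N\alpha^2\,\dot\phi_1(0)\dot F_1(0).
$$

By (5.2), $Q(\phi)=\mathbb ES(w_N)\ne0$.

We now prove (6.1). Each $p_{i,2}$ is conserved. Each pair $(q_{i,1},p_{i,1})$ therefore follows the pendulum Hamiltonian $p^2/2+\alpha\cos q$, and its initial value is independent of $\alpha$. Given $\alpha$, the mean in (6.1) equals

$$
I=\frac1{2\pi}\iint\big(\phi_1(p(t))-\phi_1(p)\big)F_1(p)\,dq\,dp .
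$$

The map $(q,p)\mapsto(-q(t),p(t))$ is an area preserving involution that exchanges $p$ and $p(t)$. Thus

$$
I=-\frac1{4\pi}\iint\big(\phi_1(p(t))-\phi_1(p)\big)\big(F_1(p(t))-F_1(p)\big)\,dq\,dp .
$$

Conservation of energy gives $|p(t)^2-p^2|\le4|\alpha|$. If $|p|\le3|\alpha|^{1/2}$, then $|p(t)-p|\le C|\alpha|^{1/2}$. Otherwise the momentum never changes sign, and $|p(t)-p|\le4|\alpha|/|p|$. Hence

$$
|I|\le C\iint|p(t)-p|^2\,dq\,dp\le C|\alpha|^{3/2}.
$$

Since $\mathbb E\alpha^2\le1/N$, estimate (6.1) follows.

Finally, either conclusion of Theorem 5.1 on $(0,t_N]$ would give

$$\frac N{t_N}\,\mathbb E\langle\phi,\mu_{t_N}-\mu_0\rangle\to Q(\phi)\neq0 .$$

By (6.1), the left side tends to zero. $\square$

**Remark 6.1.** In this example the limit law in Corollary 5.1(ii) is a nonzero multiple of a chi-square variable. So the collisional flux need not be self-averaging.

**Remark 6.2.** The example has a momentum dependent interaction and uses a zero frequency resonance. It does not exclude a longer time range for systems without such resonances, and it does not rule out a kinetic description at $t\sim N$. We leave these questions open, together with singular interactions and, for $d\ge2$, distributions that reach circular orbits.

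## 7. Bibliographical notes

The formal kinetic theory in angle–action variables goes back to Luciani and Pellat [20]. Equation (1.1) is due to Heyvaerts [16] and Chavanis [7]. For applications to discs and to one-dimensional systems see [12], [3] and [24]. The last of these lists the assumptions of the formal derivation, including the average over realizations.

The closest rigorous results concern homogeneous states. Duerinckx [8] obtained the Lenard–Balescu correction away from equilibrium on a short intermediate time scale. Duerinckx and Saint-Raymond [11] treated a linearized setting near equilibrium, on times $N^r$ with $r<1/4$. Both works describe the one-particle marginal. Duerinckx and Le Bihan [10] reached the kinetic time for a toy model. Bodineau and Le Bris [4] derived the linear Landau equation for a tagged particle in a free gas, and they discuss the open problem at $t\sim N$. For inhomogeneous backgrounds, Duerinckx and Jabin [9] studied a tagged particle in point-vortex type systems near thermal equilibrium.

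The dressed particles of Section 3 are those of Rostoker's superposition principle [23]. Hamilton [15] used this principle to derive (1.1) heuristically. The linearized description of fluctuations on bounded time intervals is due to Braun and Hepp [5], and Lancellotti [18] discusses its relation to the Lenard–Balescu equation. We control the $1/N$ correction through the derivative of the limiting flow with respect to its initial measure, solved in mild form in a dual space. This technique is used for nonlinear Markov processes by Kolokoltsov, Li and Yang [17].

The Volterra approach to damping around inhomogeneous states is standard, as is the algebraic decay caused by an elliptic point; see [2] and [14]. Estimates for particle systems near stable homogeneous states on polynomially long times were obtained by Caglioti and Rousset [6]. The trapping mechanism in Section 6 is that of O'Neil [21].
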